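\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Beta}{\operatorname{Beta}}
\newcommand{\Gam}{\operatorname{Gamma}}
\newcommand{\eps}{\varepsilon}

\title{Gaussian multiplicative chaos and random moment sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the law of the moment sequence of normalized Gaussian multiplicative chaos on an interval, the half-line and the real line, equipped with the classical weights. The canonical moments, or the recursion variables in the unbounded cases, are independent with Beta, Gamma or normal distributions. This identifies the spectral measures of the semi-infinite Jacobi, Laguerre and Hermite $\beta$-models as chaos measures for every $\beta>0$. For $\beta<2$ the measure is the atomic dual chaos. The proof also covers the circle, where the theorem of Chhaibi and Najnudel is restricted to $\beta\ge2$. As an application we prove the replica formula of Fyodorov and Le Doussal for the mean Gibbs measure, up to and including the critical temperature.
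\end{abstract}

\section{Introduction}

Let $T\subset\R$ be an interval and let $\mu$ be a probability measure on $T$ whose moments
\[
m_k=m_k(\mu)=\int_Tx^k\,\mu(dx),\qquad k=0,1,2,\ldots,
\]
are finite. As $\mu$ varies, the vectors $(m_1,\ldots,m_n)$ fill the $n$th moment space $\mathcal M_n(T)$. A random probability measure induces a distribution on each of these spaces, and for compact $T$ these distributions determine its law. Chang, Kemperman and Studden (1993) studied the uniform distribution on $\mathcal M_n([0,1])$, using the fact that it makes the canonical moments independent and Beta distributed. Dette and Nagel (2012) allowed general Beta parameters and obtained distributions on the unbounded moment spaces by letting the interval grow. They observed that the spectral measures of the tridiagonal $\beta$-models of Dumitriu and Edelman (2002) and Killip and Nenciu (2004) belong to these families. Further classes were investigated by Dette, Tomecki and Venker (2018).

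A second source of random measures is the multiplicative chaos of Kahane (1985), the renormalized exponential of a logarithmically correlated Gaussian field. The law of its total mass was predicted by Fyodorov and Bouchaud (2008) on the circle, and by Fyodorov, Le Doussal and Rosso (2009) and Ostrovsky (2009) on an interval. These predictions were proved by Remy (2020) and by Remy and Zhu (2020). Fyodorov and Le Doussal (2016) used the replica method to predict the expected moments of the normalized chaos on an interval. On the circle, Chhaibi and Najnudel (2019) found the law of the whole measure: its Verblunsky coefficients are those of the infinite circular $\beta$-ensemble; see also Lambert and Najnudel (2024). Their theorem covers $\beta\ge2$ and leaves open the identification for $\beta<2$. For the semi-infinite Hermite model, Breuer, Forrester and Smilansky (2007) found a transition of the spectral type at $\beta=2$. To our knowledge, the spectral measure has not been identified with a chaos for any $\beta$ in the Jacobi, Laguerre or Hermite case.

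This paper solves the identification problem in all four cases and for all $\beta>0$. For example, the semi-infinite tridiagonal matrix with independent entries $\mathcal N(0,2/\beta)$ on the diagonal and $\chi_{\beta k}/\sqrt\beta$ beside it has as its spectral measure the normalized chaos with weight $e^{-x^2/2}$. We start from the description of the Jacobi ensemble as a distribution on the moment space, as given by Dette and Nagel (2012). Its Beta parameters remain positive when the number of particles is replaced by zero and the Dyson index by a negative number, and we show that the resulting distribution is that of the chaos. To compare the two, we reweight the chaos by a real power of its total mass. Both objects then satisfy one system of loop equations, which determines the mixed moments of any given order when the power is sufficiently negative. Analyticity in the power completes the argument. Section~\ref{sec2} treats the equations and Section~\ref{sec3} the chaos on the interval and the circle. In Section~\ref{sec4} we reach the unbounded cases by the limiting procedure of Dette and Nagel.

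Equations of this kind are classical for $\beta$-ensembles; see Aomoto (1987) and Johansson (1998). For chaos measures they are related to the Ward identities of Kupiainen, Rhodes and Vargas (2019). The continuation in the number of particles is the idea of the replica method.

\section{Distributions on compact moment spaces}\label{sec2}

Let $\mu$ be a probability measure with infinite support in a compact interval $[s,t]$. Given $m_1,\ldots,m_{k-1}$, the possible values of the $k$th moment form an interval $[m_k^-,m_k^+]$, and the $k$th canonical moment is $p_k=(m_k-m_k^-)/(m_k^+-m_k^-)$. Canonical moments are unchanged by increasing affine maps. Every sequence in $(0,1)$ belongs to exactly one such measure, and $m_k$ is a polynomial in $p_1,\ldots,p_k$; see Dette and Studden (1997). The Jacobi matrix of $\mu$,
\begin{equation}\label{J}
J=\begin{pmatrix}d_1&c_1&&\\c_1&d_2&c_2&\\&c_2&d_3&\ddots\\&&\ddots&\ddots\end{pmatrix},
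\qquad m_k=(J^k)_{11},
\end{equation}
has the entries
\begin{equation}\label{chain}
d_k=s+z_{2k-2}+z_{2k-1},\qquad c_k^2=z_{2k-1}z_{2k},\qquad z_k=(t-s)(1-p_{k-1})p_k,
\end{equation}
where $z_0=p_0=0$. For a measure on $[0,\infty)$, the first two relations with $s=0$ define the recursion variables $z_k>0$.

We treat the interval $[0,1]$ and the circle $\T=\R/2\pi\mathbb Z$ side by side. On $\T$ the moments are $m_k=\int e^{ikx}\mu(dx)$, $k\in\mathbb Z$. The canonical moments are replaced by the Verblunsky coefficients $\alpha_0,\alpha_1,\ldots$, which range over the open unit disc, and $m_{\pm k}$ is a polynomial in the $\alpha_l$ and $\bar\alpha_l$ with $l<k$; see Simon (2005). On the circle the parameters $a,b$ below are to be ignored.

Throughout the paper we write $\kappa=1/\theta$. For $\theta>0$, $a,b>-1-\theta$ and $N\le0$, let $Q_{\theta,a,b,N}$ be the law of the random probability measure on $[0,1]$ with independent canonical moments
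\begin{equation}\label{beta}
\begin{aligned}
p_{2k-1}&\sim\Beta\bigl(\kappa(k+a)+1-N,\ \kappa(k+b)+1-N\bigr),\\
p_{2k}&\sim\Beta\bigl(\kappa k-N,\ \kappa(k+a+b+1)+2-N\bigr),\qquad k\ge1.
\end{aligned}
\end{equation}
All these parameters are positive. On $\T$ the same symbol denotes the law under which the $\alpha_k$ are independent and rotation invariant, with
\begin{equation}\label{verb}
|\alpha_k|^2\sim\Beta\bigl(1,\kappa(k+1)-N\bigr),\qquad k\ge0.
\end{equation}

The same formulas describe the finite ensembles. Let $n\ge2$ and $\vartheta,a',b'>0$, and let $(\lambda_1,\ldots,\lambda_n)$ have a density $\varrho$ proportional to
\begin{equation}\label{ens}
\prod_{l}\lambda_l^{a'}(1-\lambda_l)^{b'}\prod_{l<l'}|\lambda_l-\lambda_{l'}|^{2\vartheta}\ \text{ on }[0,1]^n,
\qquad\text{or}\qquad
\prod_{l<l'}|e^{i\lambda_l}-e^{i\lambda_{l'}}|^{2\vartheta}\ \text{ on }\T^n.
\end{equation}
Let $(w_1,\ldots,w_n)$ be an independent Dirichlet vector with all parameters equal to $\vartheta$. By Killip and Nenciu (2004), the coefficients $p_1,\ldots,p_{2n-1}$, respectively $\alpha_0,\ldots,\alpha_{n-2}$, of the measure $\sum_lw_l\delta_{\lambda_l}$ are independent. Their laws are given by \eqref{beta} and \eqref{verb} with
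\begin{equation}\label{subst}
\kappa=-\vartheta,\qquad N=-n\vartheta,\qquad a=-a'/\vartheta,\qquad b=-b'/\vartheta.
\end{equation}
The form of this result on $[0,1]$ is stated in Remark 2.6 of Dette and Nagel (2012).

To formulate the loop equations, we fix the following notation.
\[
\begin{array}{c|c|c}
&\text{interval}&\text{circle}\\\hline
W(x)&x^a(1-x)^b&1\\[2pt]
\phi_k(x)&x^k,\quad k\ge1&e^{ikx},\quad k\ne0\\[2pt]
\xi_j(x)&x^j(1-x),\quad j\ge1&e^{ijx},\quad j\ne0\\[4pt]
S_\xi(x,y)&\dfrac{\xi(x)-\xi(y)}{x-y}&\dfrac{\xi(x)-\xi(y)}{2}\cot\dfrac{x-y}{2}
\end{array}
\]
In both cases $S_\xi$ extends continuously to the diagonal, where it equals $\xi'$. Put $u_\xi=(\xi W)'/W$ and $\nu(f)=\int f\,d\nu$. For a finite measure $\nu$ and a smooth function $f$, define
\[
U_\xi(\nu,f)=\nu(\xi f'+u_\xi f),\qquad
V_\xi(\nu,f)=\iint S_\xi(x,y)f(x)f(y)\,\nu(dx)\,\nu(dy).
\]
For $\xi=\xi_j$ the functions $u_\xi$ and $S_\xi$ are (trigonometric) polynomials of total degree at most $|j|$. The \emph{loop equations} for a random probability measure $\mu$ are
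\begin{equation}\label{loop}
\E\Bigl[\mu(f)^{N-1}U_{\xi_j}(\mu,f)-\theta(N-1)\,\mu(f)^{N-2}V_{\xi_j}(\mu,f)\Bigr]=0
\end{equation}
for all $j$ and all smooth, strictly positive functions $f$.

For $\mathbf k=(k_1,\ldots,k_r)$ with $r\ge0$, substitute $f=1+\sum_lt_l\phi_{k_l}$ into the square bracket in \eqref{loop}, and let $R_{j,\mathbf k}$ be the coefficient of $t_1\cdots t_r$ in its Taylor expansion. This is a polynomial in the moments of $\mu$ and in $\theta,a,b,N$. Equation \eqref{loop} implies
\begin{equation}\label{R}
\E[R_{j,\mathbf k}]=0\qquad\text{for all }j\text{ and }\mathbf k.
\end{equation}
Indeed, for real smooth functions in place of the $\phi_{k_l}$, the expansion converges for small $t_l$, uniformly in $\mu$. The coefficient is linear in each of these functions, so complex ones are admissible as well. We call $|k_1|+\cdots+|k_r|$ the \emph{weight} of the monomial $m_{k_1}\cdots m_{k_r}$. Since $m_0=1$, only factors with nonzero index are counted.

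\begin{lemma}\label{unique}
Fix $\theta>0$, $a,b\in\R$ and $D\ge1$. There is a number $N_D<0$ with the following property. If two random probability measures satisfy \eqref{R} with the same $N\le N_D$, then they give the same expectation to every monomial of weight at most $D$.
\end{lemma}

\begin{proof}
Every monomial in $R_{j,\mathbf k}$ has weight at most $|j|+|k_1|+\cdots+|k_r|$, because $u_{\xi_j}$ and $S_{\xi_j}$ have degree at most $|j|$ and $\xi_j\phi_k'$ has degree at most $|j|+|k|$. Each differentiation of a power of $\mu(f)$ contributes one factor that is linear in $N$. As a polynomial in $N$, we therefore have
\begin{equation}\label{lead}
R_{j,\mathbf k}=-\theta N^{r+1}\,V_{\xi_j}(\mu,1)\,m_{k_1}\cdots m_{k_r}+(\text{terms of degree at most }r\text{ in }N).
\end{equation}
For $j>0$, the definition of $S_\xi$ gives
\[
V_{\xi_j}(\mu,1)=
\begin{cases}
-2m_j-\sum_{0<l<j}m_lm_{j-l}+\sum_{0\le l<j}m_lm_{j-1-l}&\text{on }[0,1],\\[3pt]
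i\,m_j+i\sum_{0<l<j}m_lm_{j-l}&\text{on }\T.
\end{cases}
\]
On $\T$, the formula for $-j$ is the complex conjugate.

Suppose that the expectations agree in all weights below $d$, where $1\le d\le D$. Let $y$ be the finite vector of differences of the expectations of the monomials of weight $d$. In each such monomial select one factor $m_j$, collect the other indices in $\mathbf k$, and divide the corresponding equation \eqref{R} by $-\theta N^{r+1}$. Subtracting the equations for the two measures yields a square system
\[
\bigl(\Lambda_d+O(1/|N|)\bigr)y=0,
\]
whose matrix depends only on $d,\theta,a,b$ and $N$. By \eqref{lead}, each row of $\Lambda_d$ has the diagonal entry $-2$ or $\pm i$, and its other nonzero entries belong to monomials with one more factor. Hence $\Lambda_d$ is triangular and invertible when the monomials are ordered by their number of factors. Thus $y=0$ if $|N|$ is large enough, and induction on $d$ proves the lemma.
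\end{proof}

\begin{theorem}\label{betaloop}
Let $\theta>0$, $a,b>-1-\theta$ and $N\le0$. A random measure with law $Q_{\theta,a,b,N}$ satisfies \eqref{R}.
\end{theorem}

\begin{proof}
We first verify \eqref{loop} for the finite ensemble $\mu=\sum_lw_l\delta_{\lambda_l}$, with $\vartheta>1$ and the parameters \eqref{subst}. In particular $\theta=-1/\vartheta$. Writing the Dirichlet weights as normalized Gamma variables gives the classical identity
\[
\E[\mu(f)^N\mid\lambda]=\Psi:=\prod_lf(\lambda_l)^{-\vartheta}.
\]
Differentiate it with respect to $f$ in the directions $g$ and $h$. With $f_l=f(\lambda_l)$, and similarly for other functions, we obtain
\begin{align*}
N\,\E[\mu(f)^{N-1}\mu(g)\mid\lambda]&=-\vartheta\Psi\sum_l\frac{g_l}{f_l},\\
N(N-1)\,\E[\mu(f)^{N-2}\mu(g)\mu(h)\mid\lambda]&=\Psi\Bigl(\vartheta^2\sum_{l,l'}\frac{g_lh_{l'}}{f_lf_{l'}}+\vartheta\sum_l\frac{g_lh_l}{f_l^2}\Bigr).
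\end{align*}
For $\xi=\xi_j$, the kernel $S_\xi$ is a finite sum of products. Therefore $N$ times the conditional expectation of the square bracket in \eqref{loop} equals
\[
\Psi\Bigl\{-\vartheta\sum_l\Bigl(\frac{\xi f'}{f}+u_\xi\Bigr)(\lambda_l)+\vartheta\sum_{l,l'}S_\xi(\lambda_l,\lambda_{l'})+\sum_l\xi'(\lambda_l)\Bigr\}.
\]
Inserting $u_\xi=\xi'+\xi W'/W$ and $S_\xi(x,x)=\xi'(x)$, we can rewrite this as
\[
\Psi\Bigl\{\sum_l\Bigl(\xi'-\vartheta\xi\frac{f'}{f}-\vartheta\xi\frac{W'}{W}\Bigr)(\lambda_l)+\vartheta\sum_{l\ne l'}S_\xi(\lambda_l,\lambda_{l'})\Bigr\}
=\frac1\varrho\sum_l\frac{\partial}{\partial\lambda_l}\bigl(\xi(\lambda_l)\Psi\varrho\bigr).
\]
Here we used that $W^{-\vartheta}$ is the one-particle weight in \eqref{ens}. The expectation of the last expression vanishes, since $\xi\varrho$ is zero at the endpoints of the interval and periodic on the circle. This proves \eqref{loop}, and hence \eqref{R}, for the finite ensemble.

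Now fix $j$ and $\mathbf k$, and express $R_{j,\mathbf k}$ as a polynomial in finitely many canonical moments or Verblunsky coefficients. With $(x)_l=x(x+1)\cdots(x+l-1)$, a $\Beta(A,B)$ variable has $l$th moment $(A)_l/(A+B)_l$. On the circle we also have $\E[\alpha_k^l\bar\alpha_k^{l'}]=0$ for $l\ne l'$. Evaluating $\E[R_{j,\mathbf k}]$ with the parameters in \eqref{beta} or \eqref{verb} therefore produces a rational function of $(\kappa,a,b,N)$. Its denominator is a product of powers of $\kappa$ and factors $A+B+l$ with $l\ge0$. It is nonzero in the range of the theorem, and also at the points \eqref{subst} for large $n$.

By the first part of the proof, this rational function vanishes at \eqref{subst} for all large integers $n$, all $\vartheta>1$ and all $a',b'>0$. It must then vanish identically.
\end{proof}

\section{Random moments of multiplicative chaos}\label{sec3}

Let $X$ be a centered Gaussian field with covariance
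\[
-2\log|x-y|+\log(1+x^2)+\log(1+y^2)\ \text{ on }\R,
\qquad\text{or}\qquad-2\log|e^{ix}-e^{iy}|\ \text{ on }\T.
\]
Let $X_\eps$ be its convolution with $\eps^{-1}\rho(\cdot/\eps)$, where $\rho$ is a smooth even probability density with compact support. For $0<\theta<1$ the subcritical chaos is
\begin{equation}\label{sub}
M_\theta(dx)=\lim_{\eps\to0}\eps^\theta e^{\sqrt\theta X_\eps(x)}\,dx.
\end{equation}
In the usual notation, with covariance $-\log|x-y|$ and exponent $\gamma$, one has $\theta=\gamma^2/2$. We use three known facts. They hold whenever the covariance differs locally from $-2\log|x-y|$ by a smooth function.
\begin{enumerate}
\item[(C1)] The limit \eqref{sub} exists in probability in the vague topology. It has no atoms, and the mass of a nonempty bounded open interval has finite moments of all negative orders. See Rhodes and Vargas (2014) and Berestycki (2017).
\item[(C2)] Almost surely, $\int_0^1x^a(1-x)^bM_\theta(dx)<\infty$ if $a,b>-1-\theta$. See Remy and Zhu (2020).
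\item[(C3)] The limit $M_1=\lim_{\theta\uparrow1}(1-\theta)^{-1}M_\theta$ exists in probability in the vague topology, and it charges every open interval. It is the critical chaos. See Aru, Powell and Sep\'ulveda (2019) and Powell (2021).
\end{enumerate}
For $\theta>1$ we let $M_\theta$ be the atomic dual chaos of Barral, Jin, Rhodes and Vargas (2013). Conditionally on the subcritical chaos $M_\kappa$, where $\kappa=1/\theta<1$, it is the $\kappa$-stable random measure defined by
\begin{equation}\label{dual}
\E\bigl[e^{-M_\theta(f)}\mid M_\kappa\bigr]=e^{-M_\kappa(f^\kappa)},\qquad f\ge0\text{ measurable}.
\end{equation}

For a weight $W$ with $0<M_\theta(W)<\infty$, define the \emph{normalized chaos}
\[
\mu_{\theta,W}(dx)=\frac{W(x)M_\theta(dx)}{M_\theta(W)}.
\]
Adding a random constant to $X$ does not affect the law of this measure. Modulo constants, the law of the field on $\R$ is determined by the kernel $-2\log|x-y|$. This has two consequences. First, the law of $\mu_{\theta,W}$ is covariant under affine maps of $\R$. Second, on a neighborhood of $[0,1]$ we may use the stationary field with covariance $2\log(2/|x-y|)$, which is positive definite on intervals of length $2$. We make this choice for the rest of the section.

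For $\theta>1$, formula \eqref{dual} shows that $WM_\theta$ is the $\kappa$-stable measure directed by $W^\kappa M_\kappa$. One of these measures is finite and nonzero exactly when the other is. In that case the Poisson representation of a stable measure gives
\begin{equation}\label{PD}
\mu_{\theta,W}=\sum_lq_l\delta_{x_l}.
\end{equation}
Here $(q_l)$ has the Poisson--Dirichlet distribution $\mathrm{PD}(\kappa,0)$ of Pitman and Yor (1997). It is independent of the points $x_l$, which are conditionally independent samples from $\mu_{\kappa,W^\kappa}$.

We return to the weights $W$ of Section~\ref{sec2}. The next lemma provides the loop equations for the chaos.

\begin{lemma}\label{ward}
Let $\theta\ne1$ and $a,b>-1-\theta$. Put $Y=WM_\theta$ on $(0,1)$ or on $\T$, and $Z=Y(1)$. Then $0<Z<\infty$ almost surely, and $\E[Z^N]<\infty$ for all $N<0$. For every $j$ and every smooth, strictly positive $f$ on $[0,1]$ or $\T$,
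\begin{equation}\label{laplace}
\E\Bigl[e^{-Y(f)}\bigl(U_{\xi_j}(Y,f)+\theta V_{\xi_j}(Y,f)\bigr)\Bigr]=0.
\end{equation}
\end{lemma}

\begin{proof}
Let first $\theta<1$. The statements about $Z$ follow from (C1) and (C2). Let $\xi$ and $f\ge0$ be smooth, with $f>0$ on the support of $\xi$. On the interval we assume for the moment that both have compact support in $(0,1)$.

Denote the covariances of $X$ and $X_\eps$ by $K(x-y)$ and $K_\eps(x-y)$. Put $H_\eps=\eps^\theta e^{\sqrt\theta X_\eps}$ and $Y_\eps=WH_\eps\,dx$. By stationarity, $C_\eps=\E[H_\eps(x)]$ does not depend on $x$. The Cameron--Martin formula gives
\[
G(x):=\E\bigl[H_\eps(x)e^{-Y_\eps(f)}\bigr]
=C_\eps\,\E\Bigl[\exp\Bigl(-\int f(y)e^{\theta K_\eps(x-y)}\,Y_\eps(dy)\Bigr)\Bigr].
\]
Differentiating the right-hand side and using the same formula backwards, we find
\[
G'(x)=-\theta\,\E\Bigl[H_\eps(x)e^{-Y_\eps(f)}\int K_\eps'(x-y)f(y)\,Y_\eps(dy)\Bigr].
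\]
Since $K_\eps'$ is odd, the identity $\int(\xi fWG)'\,dx=0$ becomes
\begin{equation}\label{eps}
\E\Bigl[e^{-Y_\eps(f)}\Bigl(U_\xi(Y_\eps,f)-\frac\theta2\iint\bigl(\xi(x)-\xi(y)\bigr)K_\eps'(x-y)f(x)f(y)\,Y_\eps(dx)Y_\eps(dy)\Bigr)\Bigr]=0.
\end{equation}

Near zero, $K(t)+2\log|t|$ is smooth. Hence $|K_\eps'(t)|\le C/\max(|t|,\eps)$, where $|t|$ denotes the distance to $0$. The kernels $(\xi(x)-\xi(y))K_\eps'(x-y)$ are therefore uniformly bounded. Away from the diagonal they converge locally uniformly to
\[
\bigl(\xi(x)-\xi(y)\bigr)K'(x-y)=-2S_\xi(x,y).
\]
By (C1), $Y_\eps\to Y$ in probability and $Y\otimes Y$ does not charge the diagonal. So the random variable in \eqref{eps} converges in probability. As $|\xi f'+u_\xi f|\le Cf$, it is bounded in absolute value by
\begin{equation}\label{bound}
C\bigl(Y_\eps(f)+Y_\eps(f)^2\bigr)e^{-Y_\eps(f)}\le C'.
\end{equation}
Passing to the limit proves \eqref{laplace} with $\xi$ in place of $\xi_j$. On the circle this is the assertion.

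On the interval, let $f$ be as in the lemma. Choose smooth cutoffs $\chi_\delta$ and $\tilde\chi_\delta$ with values in $[0,1]$ and compact support in $(0,1)$. We require that $\chi_\delta=1$ on $[\delta,1-\delta]$, that $|\chi_\delta'|\le C/\delta$, and that $\tilde\chi_\delta=1$ near the support of $\chi_\delta$. Apply the result just proved to $\xi_j\chi_\delta$ and $f\tilde\chi_\delta$. Because $|\xi_j(x)|\le x(1-x)$, the functions $u_{\xi_j\chi_\delta}$ and $S_{\xi_j\chi_\delta}$ are bounded uniformly in $\delta$. They converge pointwise in $(0,1)$ and $(0,1)^2$ to $u_{\xi_j}$ and $S_{\xi_j}$. The measure $Y$ is finite, and the analogue of \eqref{bound} holds uniformly in $\delta$. Dominated convergence now gives \eqref{laplace}.

Next let $\theta>1$ and put $\tilde Y=W^\kappa M_\kappa$. The exponents $\kappa a$ and $\kappa b$ exceed $-1-\kappa$, so the first part applies to $\tilde Y$ with parameter $\kappa$. Thus $0<Z<\infty$, and for $v>0$ formula \eqref{dual} yields
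\[
\E[Z^{-v}]=\frac1{\Gamma(v)}\int_0^\infty t^{v-1}\,\E\bigl[e^{-t^\kappa\tilde Y(1)}\bigr]\,dt
=\frac{\Gamma(v/\kappa)}{\kappa\Gamma(v)}\,\E\bigl[\tilde Y(1)^{-v/\kappa}\bigr]<\infty.
\]
Put $F=f^\kappa$. Differentiating $\E[e^{-Y(f)}\mid\tilde Y]=e^{-\tilde Y(F)}$ in bounded directions $g$ and $h$ gives
\begin{align*}
\E\bigl[e^{-Y(f)}Y(g)\mid\tilde Y\bigr]&=e^{-\tilde Y(F)}\,\kappa\,\tilde Y(Fg/f),\\
\E\bigl[e^{-Y(f)}Y(g)Y(h)\mid\tilde Y\bigr]&=e^{-\tilde Y(F)}\bigl\{\kappa^2\,\tilde Y(Fg/f)\,\tilde Y(Fh/f)+\kappa(1-\kappa)\,\tilde Y(Fgh/f^2)\bigr\}.
\end{align*}
With $\xi=\xi_j$ and $\theta\kappa=1$, the conditional expectation of the random variable in \eqref{laplace} is therefore
\[
e^{-\tilde Y(F)}\Bigl\{\tilde Y\bigl(\xi F'+(\kappa u_\xi+(1-\kappa)\xi')F\bigr)+\kappa V_\xi(\tilde Y,F)\Bigr\}.
\]
Since $\kappa u_\xi+(1-\kappa)\xi'=(\xi W^\kappa)'/W^\kappa$, this is the random variable in \eqref{laplace} for the subcritical measure $\tilde Y$ and the function $F$. Its expectation is zero.
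\end{proof}

We can now prove the main result. Part (b) with $\theta\le1$ is the theorem of Chhaibi and Najnudel (2019), for which the argument gives another proof.

\begin{theorem}\label{main}
Let $\theta>0$ and $\kappa=1/\theta$.
\begin{enumerate}
\item[(a)] Let $W(x)=x^a(1-x)^b$ on $(0,1)$, with $a,b>-1-\theta$. Then $0<M_\theta(W)<\infty$ almost surely. The canonical moments of $\mu_{\theta,W}$ are independent, and for $k\ge1$
\[
p_{2k-1}\sim\Beta\bigl(\kappa(k+a)+1,\ \kappa(k+b)+1\bigr),\qquad
p_{2k}\sim\Beta\bigl(\kappa k,\ \kappa(k+a+b+1)+2\bigr).
\]
\item[(b)] The Verblunsky coefficients of the normalized chaos $\mu_{\theta,1}$ on $\T$ are independent and rotation invariant, and $|\alpha_k|^2\sim\Beta(1,\kappa(k+1))$ for $k\ge0$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have to show that $\mu=\mu_{\theta,W}$ has the law $Q_{\theta,a,b,0}$.

Let first $\theta\ne1$, and let $N<0$. Replace $f$ by $tf$ in \eqref{laplace} and integrate against $t^{-N-1}dt$ over $(0,\infty)$. Fubini's theorem applies, because $|U|\le CZ$, $|V|\le CZ^2$, $Y(f)\ge Z\min f$ and $\E[Z^N]<\infty$. The result is
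\[
\E\Bigl[\Gamma(1-N)\,Y(f)^{N-1}U_{\xi_j}(Y,f)+\theta\,\Gamma(2-N)\,Y(f)^{N-2}V_{\xi_j}(Y,f)\Bigr]=0.
\]
Since $Y=Z\mu$ and $\Gamma(2-N)=(1-N)\Gamma(1-N)$, this says that $\mu$ satisfies \eqref{loop} under the probability measure with density $Z^N/\E[Z^N]$.

Let $\Phi$ be a monomial in the moments, of weight $D$. By Lemma~\ref{unique} and Theorem~\ref{betaloop},
\begin{equation}\label{tilt}
\frac{\E[Z^N\Phi(\mu)]}{\E[Z^N]}=\int\Phi\,dQ_{\theta,a,b,N}
\end{equation}
for all $N\le N_D$. The function $\Phi$ is bounded and $Z$ has all negative moments. Hence the left-hand side is real analytic on $(-\infty,0)$, and by dominated convergence it is continuous on $(-\infty,0]$. The right-hand side is a rational function of $N$ without poles in $(-\infty,0]$. It follows that \eqref{tilt} holds for all $N\le0$.

Take $N=0$. The random variables $m_k(\mu)$ are bounded, so their mixed moments determine their joint law, and this in turn determines the law of $\mu$. The theorem follows for $\theta\ne1$.

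It remains to treat $\theta=1$. The parameters in \eqref{beta} and \eqref{verb} are continuous in $\theta$, so $Q_{\theta,a,b,0}\to Q_{1,a,b,0}$ weakly as $\theta\uparrow1$. It is enough to prove that $M_1(W)<\infty$ and that $\mu_{\theta,W}\to\mu_{1,W}$ in probability. On the circle this is immediate from (C3).

On the interval we must show that no mass accumulates at the endpoints. Choose $v\in(0,1]$ with $a-v>-2$, and let $\mu_\theta'$ be the normalized chaos with exponents $a-v$ and $b$. For $\theta$ close to $1$ the subcritical case applies to it, and
\[
\mu_{\theta,W}((0,\delta])=\frac{\int_0^\delta x^v\,\mu_\theta'(dx)}{\int_0^1x^v\,\mu_\theta'(dx)}\le\frac{\delta^v}{m_1(\mu_\theta')}.
\]
The denominator is the first canonical moment of $\mu_\theta'$. It has a Beta distribution whose parameters converge to positive limits, so its reciprocal is tight. The same argument works at the endpoint $1$. Let $g_\delta\uparrow1$ be continuous cutoffs with compact support in $(0,1)$. We have shown that, for each $\eta>0$,
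\begin{equation}\label{tight}
\lim_{\delta\to0}\limsup_{\theta\uparrow1}\mathbb P\bigl(M_\theta(W)>(1+\eta)M_\theta(Wg_\delta)\bigr)=0.
\end{equation}
Replace $M_\theta(W)$ in this event by the smaller quantity $M_\theta(Wg_{\delta'})$, pass to the limit by (C3), and then let $\delta'\to0$. This gives
\[
\lim_{\delta\to0}\mathbb P\bigl(M_1(W)>(1+\eta)M_1(Wg_\delta)\bigr)=0,
\]
and therefore $M_1(W)<\infty$ almost surely. For each small fixed $\delta$, (C3) shows that $\mu_{\theta,Wg_\delta}\to\mu_{1,Wg_\delta}$ in probability. By \eqref{tight} and the last display, the total variation error made by inserting $g_\delta$ tends to zero in probability as $\delta\to0$. This proves the required convergence.
\end{proof}

\begin{remark}
Put $\beta=2\kappa$. The variables $p_1,\ldots,p_{2n-1}$ in part (a), read in reverse order, have the laws of the canonical moments of the Jacobi ensemble \eqref{ens} with $\vartheta=\beta/2$, $a'=\kappa(a+1)$ and $b'=\kappa(b+1)$. So $\mu_{\theta,W}$ is the spectral measure of the semi-infinite Jacobi $\beta$-model. In the same way, part (b) describes the infinite circular $\beta$-ensemble. For $\beta<2$, formula \eqref{PD} shows that the atoms of these spectral measures have $\mathrm{PD}(\beta/2,0)$ masses. Their positions are sampled from a subcritical chaos. This differs from the frozen measure of Madaule, Rhodes and Vargas (2016), whose atoms are sampled from the critical chaos.
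\end{remark}

\begin{remark}
For $\theta\ne1$, identity \eqref{tilt} shows that reweighting by $Z^N$ with $N\le0$ turns the law of the normalized chaos into $Q_{\theta,a,b,N}$. For $\theta<1$, Remy and Zhu (2020) computed $\E[Z^N]$ on the interval. The two results together determine the joint law of the total mass and all moments.
\end{remark}

We finish this section with the replica formula. For the Jacobi ensemble \eqref{ens}, put
\[
\mathcal J_k(n,\vartheta,a',b')=\E\Bigl[\frac1n\sum_{l=1}^n\lambda_l^k\Bigr].
\]
This is the expectation of the $k$th moment of $\sum_lw_l\delta_{\lambda_l}$. For $2n-1\ge k$ it is therefore given by a rational function of its four arguments, which we denote by the same symbol. Fyodorov and Le Doussal (2016) predicted the following identity.

\begin{corollary}\label{replica}
Let $0<\theta\le1$ and $W(x)=x^a(1-x)^b$ with $a,b>-1-\theta$. Then
\[
\E[m_k(\mu_{\theta,W})]=\mathcal J_k(0,-\theta,a,b),\qquad k\ge1.
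\]
\end{corollary}

\begin{proof}
At $(n,\vartheta,a',b')=(0,-\theta,a,b)$, the substitution \eqref{subst} turns \eqref{beta} into the parameters of $Q_{1/\theta,\,a/\theta,\,b/\theta,\,0}$, all of which are positive. By Theorem~\ref{main}, the right-hand side is thus $\E[m_k(\mu_{1/\theta,W^{1/\theta}})]$. For $\theta=1$ this is the assertion. For $\theta<1$, formula \eqref{PD} shows that the atoms of $\mu_{1/\theta,W^{1/\theta}}$ are sampled from $\mu_{\theta,W}$, independently of their masses. The two random measures therefore have the same mean.
\end{proof}

\begin{remark}
Take $\theta=1$ and $a=b=1$, and transfer the measure to $[-1,1]$. The first four canonical moments have Beta distributions with parameters $(3,3)$, $(1,6)$, $(4,4)$ and $(2,7)$. From \eqref{chain} and
\[
m_2=d_1^2+c_1^2,\qquad m_4=d_1^4+c_1^2(3d_1^2+2d_1d_2+d_2^2+c_1^2+c_2^2),
\]
we obtain $\E[m_2]=13/49$ and $\E[m_4]=20/147$. For $\theta=1$ and $a=b=0$ on $[0,1]$, we get $\E[m_2]=17/50$. Fyodorov and Le Doussal (2016) conjecture these values for the position of the maximum of, respectively, the GUE characteristic polynomial and fractional Brownian motion with Hurst index zero. We have proved that they are the expected moments of the normalized critical chaos. The identification of its mean with the limiting law of the maximizer in those models is a separate question, which we do not address.
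\end{remark}

\section{Multiplicative chaos on unbounded moment spaces}\label{sec4}

We now let the interval grow, as Dette and Nagel (2012) did for their densities. The corresponding limit of chaos measures is simple, because all the intervals can be equipped with the same measure $M_\theta$ on $\R$. We write $\Gam(A,\kappa)$ for the Gamma distribution with shape $A$ and rate $\kappa$.

\begin{theorem}\label{unbounded}
Let $\theta>0$ and $\kappa=1/\theta$. For each of the following weights, almost surely $0<M_\theta(W)<\infty$ and all moments of $\mu_{\theta,W}$ are finite.
\begin{enumerate}
\item[(a)] If $W(x)=x^ae^{-x}$ on $(0,\infty)$ with $a>-1-\theta$, then the recursion variables of $\mu_{\theta,W}$ are independent, and
\[
z_{2k-1}\sim\Gam\bigl(\kappa(k+a)+1,\kappa\bigr),\qquad z_{2k}\sim\Gam(\kappa k,\kappa),\qquad k\ge1.
\]
\item[(b)] If $W(x)=e^{-x^2/2}$ on $\R$, then the entries of the Jacobi matrix of $\mu_{\theta,W}$ are independent, and
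\[
d_k\sim\mathcal N(0,\theta),\qquad c_k^2\sim\Gam(\kappa k,\kappa),\qquad k\ge1.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
For $L\in\mathbb N$ define
\[
W_L(x)=x^a(1-x/L)^L\,\mathbf 1_{(0,L)}(x)\quad\text{in case (a)},\qquad
W_L(x)=\bigl(1-x^2/(2L)\bigr)_+^L\quad\text{in case (b)}.
\]
Then $W_L\uparrow W$. By affine covariance and Theorem~\ref{main}, the canonical moments of $\mu_L=\mu_{\theta,W_L}$ are independent. Their laws are given by \eqref{beta} with $N=0$ and the exponents $(a,L)$ or $(L,L)$, respectively.

In case (a), the variables $Lp_k$ converge in distribution to the stated Gamma laws. In particular $p_k\to0$ in probability, and $z_k=L(1-p_{k-1})p_k$ has the same limit as $Lp_k$. In case (b),
\[
\sqrt{8L}\,\bigl(p_{2k-1}-\tfrac12\bigr)\to\mathcal N(0,\theta),\qquad 2Lp_{2k}\to\Gam(\kappa k,\kappa)
\]
in distribution. Formula \eqref{chain} with $t=-s=\sqrt{2L}$ gives
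\[
d_k=\sqrt{8L}\,\bigl(p_{2k-1}-\tfrac12\bigr)+o_P(1),\qquad c_k^2=2Lp_{2k}+o_P(1).
\]
In both cases the limits are independent. The moments are polynomials in these variables. Hence the moment sequence of $\mu_L$ converges in distribution to that of a Jacobi matrix with the laws stated in the theorem. In particular, each moment of $\mu_L$ is tight.

On any bounded set, $W$ is at most a constant multiple of $W_L$ for some $L$. So $WM_\theta$ is finite on bounded sets. On the event $\{M_\theta(W)=\infty\}$, the $\mu_L$-mass of every bounded set would tend to zero, and $m_2(\mu_L)$ would tend to infinity. By tightness this event has probability zero. Monotone convergence now shows that, almost surely,
\[
\int|x|^k\,\mu_L(dx)\longrightarrow\int|x|^k\,\mu_{\theta,W}(dx),
\]
and tightness of the even moments shows that the limit is finite. By dominated convergence, $m_k(\mu_L)\to m_k(\mu_{\theta,W})$ almost surely for every $k$. Thus the moment sequence of $\mu_{\theta,W}$ has the limiting law found above. The moments determine the Jacobi matrix and the recursion variables, so the theorem is proved.
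\end{proof}

Part (b) identifies the spectral measure of the operator studied by Breuer, Forrester and Smilansky (2007).

\begin{corollary}
Let $\beta>0$, and let $J$ be the semi-infinite matrix \eqref{J} with independent entries $d_k\sim\mathcal N(0,2/\beta)$ and $c_k\sim\chi_{\beta k}/\sqrt\beta$. Almost surely $J$ is essentially self-adjoint on the finitely supported sequences. Its spectral measure at the first coordinate vector has the law of
\[
\frac{e^{-x^2/2}M_{2/\beta}(dx)}{\int_\R e^{-y^2/2}M_{2/\beta}(dy)}.
\]
For $\beta>2$ this is a subcritical chaos, and for $\beta=2$ it is the critical chaos. For $\beta<2$ it is purely atomic with $\mathrm{PD}(\beta/2,0)$ masses. The atoms are then sampled from the normalized measure $e^{-\beta x^2/4}M_{\beta/2}(dx)$, independently of the masses.
\end{corollary}

\begin{proof}
These are the laws in Theorem~\ref{unbounded}(b) with $\kappa=\beta/2$. By the Borel--Cantelli lemma, $c_k^2/k\to1$ almost surely, and so $\sum_k1/c_k=\infty$. Carleman's criterion shows that $J$ is essentially self-adjoint and that its spectral measure is the only measure with this Jacobi matrix. The last assertions follow from \eqref{PD}.
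\end{proof}

\begin{remark}
In case (a) of Theorem~\ref{unbounded} we have $c_k/k\to1$ almost surely, so Carleman's criterion applies again. The spectral measure of the semi-infinite Laguerre model is therefore the normalized chaos with weight $x^ae^{-x}$. As $\theta\to0$, the random coefficients in Theorems~\ref{main}(a) and~\ref{unbounded} converge, for $a,b>-1$, to those of the classical Jacobi, Laguerre and Hermite polynomials.
\end{remark}

\end{document}
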